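\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{\sc Theorem}
\newtheorem{proposition}{\sc Proposition}
\newtheorem*{definition}{\sc Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\nv}{\widehat{\operatorname{vol}}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}

\title[Stable degeneration of analytic singularities]
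{A stable degeneration theorem for analytic singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study klt singularities of complex spaces, with no algebraicity assumption. We prove that the normalized volume has a unique minimizing valuation up to scaling, and that this valuation degenerates the singularity to an algebraic K-semistable log Fano cone. We also prove that every analytic symplectic singularity is algebraic. This yields Kaledin's conjecture in the analytic category: every such singularity is conical.
\end{abstract}
\maketitle

\section*{Introduction}

A Kawamata log terminal (klt) singularity of an algebraic variety degenerates in a canonical way to a cone. The degeneration is defined by the valuation which minimizes the normalized volume, and the cone is K-semistable. This was conjectured by Li and by Li and Xu (\cite{Li}, \cite{LX}) and proved by Blum, Li, Xu and Zhuang (\cite{Blum}, \cite{LX}, \cite{Xu}, \cite{XZ1}, \cite{XZ2}).

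For a symplectic singularity, Kaledin conjectured that the singularity is itself a cone (\cite{K1}, \cite{K2}). Namikawa and Odaka proved this for points of smoothable projective symplectic varieties (\cite{NO}). Xu and Zhuang have recently proved it for all algebraic symplectic singularities (\cite{XZ4}, see also \cite{Odaka}).

Both statements make sense for germs of complex spaces. For isolated singularities this is no more general, because isolated singularities are algebraic (\cite{Artin}). The same holds for points of compact K\"ahler klt spaces with numerically trivial canonical class (\cite{BGL}). In general, however, analytic singularities are not algebraic (\cite{Whitney}), and there are klt examples in dimension four. To our knowledge, neither statement was known for arbitrary analytic germs. We prove both of them here. The algebraic theorems are used as an input and are not reproved.

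We realize the germ as a transcendental slice of an algebraic variety and then move the slice. This way of approximating analytic germs is familiar in equisingularity theory (see \cite{BPR}), and truncation is a standard tool in the study of log canonical thresholds (\cite{dFEM2}). The difficulty is that the order of approximation needed to carry a degeneration over to the original germ depends on that degeneration, which changes with the approximation. We overcome it by bounding the local volumes of suitable algebraic slices from below, uniformly in the order. In the symplectic case we show that the ambient variety can be chosen so that moving the slice does not change it at all.

Section 1 contains the definitions and three propositions on valuations and cones. The two main results, Theorems \ref{T::main} and \ref{T::sympl}, are stated in Section 2. The first is proved in Section 3 and the second in Section 4. The appendix shows that a symplectic form has a primitive near a singular point, a fact needed in Section 4.

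\section{Klt singularities and their degenerations}

\subsection{Klt germs}
\label{SS::klt}

Let $(X,x)$ be a normal complex analytic germ of dimension $n\geq 2$, with local ring $(R,\fm)$. Let $\Delta$ be an effective $\Q$-divisor such that $r(K_X+\Delta)$ is Cartier for some integer $r>0$. A generator $\sigma$ of $\cO_X(r(K_X+\Delta))$ is a meromorphic $r$-canonical form, and
$$\Delta=-\tfrac1r\dv\sigma .$$
The pair is {\em klt} if every divisor over it has positive log discrepancy. This property, as well as log canonical thresholds, can be read off a projective log resolution. Hence they are the same for the germ and for the excellent scheme $\Spec R$.

We use two standard facts, both valid for complex spaces (see \cite{Fujino} and \cite{FA}, 17.4 and 17.6).
\begin{enumerate}
\item Klt singularities are rational, and in particular Cohen--Macaulay.
\item (Inversion of adjunction.) Let $H$ be a normal Cartier divisor in a normal space $Z$. Let $B$ be an effective $\Q$-divisor not containing $H$, with $K_Z+B$ $\Q$-Cartier. If $(H,B|_H)$ is klt, then $(Z,B+H)$ is plt near $H$. In particular $(Z,B+\lambda H)$ is klt near $H$ for $0\leq\lambda<1$.
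\end{enumerate}

\subsection{The normalized volume}

By a {\em valuation} we mean a real valuation of the fraction field of $R$ which is nonnegative on $R$ and positive on $\fm$. We put
$$\fa_\lambda(v)=\{f\in R: v(f)\geq\lambda\},\qquad
\gr_vR=\bigoplus_\lambda\fa_\lambda(v)/\fa_{>\lambda}(v),$$
and write $\ini f\in\gr_vR$ for the initial form of $f$.

The log discrepancy $A(v)\in(0,\infty]$ with respect to a klt pair $(X,\Delta)$ is defined on a log resolution of $\Spec R$, as in \cite{JM} and \cite{BFFU}. It satisfies $A(v)\geq\lct(\fa)\,v(\fa)$ for every nonzero ideal $\fa\subset\fm$.

\begin{definition}[\cite{Li}]{\rm The {\em volume} and the {\em normalized volume} of $v$ are
$$\vol(v)=\limsup_{p\to\infty}\frac{n!}{p^n}\dim_\C R/\fa_p(v),\qquad
\nv(v)=A(v)^n\vol(v),$$
where $\nv(v)=\infty$ if $A(v)=\infty$. The infimum of $\nv$ is the {\em local volume} of the germ.}
\end{definition}

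The local volume of $(\C^n,0)$ is $n^n$ (\cite{dFEM1}, \cite{Li}). The next formula is well known in the algebraic setting. We write $df=df_1\wedge\dots\wedge df_n$.

\begin{proposition}
\label{P::A}
Let $v$ be a valuation and let $f_1,\dots,f_n\in R$ have algebraically independent initial forms. Then $v$ is quasi-monomial and $df\neq0$. If $\sigma=a\,(df)^r$, then
$$A(v)=\sum_{i=1}^n v(f_i)+\tfrac1r\,v(a).$$
\end{proposition}

\begin{proof}
The transcendence degree of $\gr_vR$ over $\C$ is the sum of the rational rank of $v$ and the transcendence degree of its residue field. So $v$ is an Abhyankar valuation, and it is quasi-monomial by \cite{JM}, Proposition 3.7. Thus there is a log resolution of $\Spec R$ on which $v$ is monomial in parameters $u_1,\dots,u_k$ at a point $\eta$ of the closed fibre.

Choose units $u_{k+1},\dots,u_n$ at $\eta$ whose residues form a transcendence basis of $\C(\eta)$. The derivations $u_j\partial/\partial u_j$ preserve the local ring at $\eta$ and its monomial ideals, hence the filtration of $v$. The derivations which they induce on the fraction field of $\gr_vR$ form the basis dual to the $d\log\ini u_j$. Therefore
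$$\Theta=\det\Big(\frac{u_j}{f_i}\frac{\partial f_i}{\partial u_j}\Big)$$
has nonnegative value, and its class in degree zero is the logarithmic Jacobian of the $\ini f_i$. This Jacobian is nonzero, so $v(\Theta)=0$. Now
$$\sigma=a\,(f_1\cdots f_n\Theta)^r(d\log u_1\wedge\dots\wedge d\log u_n)^r,$$
and by definition $rA(v)$ is the value of the coefficient.
\end{proof}

\subsection{Initial degenerations}
\label{SS::initial}

Write $R=\C\{y_1,\dots,y_e\}/I$ and give the variables positive real weights. The initial form of a series is its part of lowest weight. The weight filtration induces a filtration of $R$ with graded ring
$$\Gamma=\C[y]/\ini I .$$
This filtration is linearly equivalent to the $\fm$-adic one, so $\dim\Gamma=n$. If $\Gamma$ is a domain, the filtration is that of a valuation.

Assume that $\Gamma$ is a normal domain and put $C=\Spec\Gamma$. Write $\Delta=\sum d_iD_i$ with reduced divisors $D_i$. The {\em degeneration} of $\Delta$ is the divisor $\Delta_0=\sum d_iD_{i,0}$ on $C$, where $D_{i,0}$ is the $(n-1)$-cycle defined by the initial ideal of $D_i$.

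\begin{proposition}
\label{P::initial}
Suppose that $y_1,\dots,y_n$ are algebraically independent in $\Gamma$. Put $dy=dy_1\wedge\dots\wedge dy_n$ and write $\sigma=(a/b)(dy)^r$ with $a,b\in R$.
\begin{enumerate}
\item We have $\Delta_0=-\frac1r\dv\sigma_0$, where $\sigma_0=(\ini a/\ini b)(dy)^r$.
\item If $(C,\Delta_0)$ is klt, then for every $\fm$-primary ideal $\fa$,
$$\lct(X,\Delta;\fa)\geq\lct(C,\Delta_0;\ini\fa).$$
\end{enumerate}
\end{proposition}

\begin{proof}
We first reduce to integral weights. Let $\mathfrak j\subset\C\{y\}$ run through $I$, the ideals of the $D_i$, and the preimage of $\fa$. In each $\mathfrak j$ choose finitely many series whose initial forms generate $\ini\mathfrak j$. Choose also lifts of $a$ and $b$ of maximal weight.

Move the weights slightly to rational ones, keeping all rational linear relations between them, and denote the new initial forms by $\ini'$. The initial forms of the chosen series do not change, so $\ini'\mathfrak j\supset\ini\mathfrak j$. A monomial basis of $\C[y]/\ini\mathfrak j$ therefore contains one of $\C[y]/\ini'\mathfrak j$. Both are topological bases of the completion of $\C\{y\}/\mathfrak j$, so they coincide. Hence $\ini'\mathfrak j=\ini\mathfrak j$. After scaling, we may assume that the weights $w_i$ are integers.

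For a series $F$ whose initial form has weight $\lambda$, put
$$\tilde F(y,t)=t^{-\lambda}F(t^{w_1}y_1,\dots,t^{w_e}y_e).$$
The series $\tilde F$ with $F\in\mathfrak j$ define the usual flat degeneration of $\mathfrak j$ to $\ini\mathfrak j$. For $\mathfrak j=I$ we obtain a germ $\cZ\subset(\C^e\times\C,0)$. Its fibre at $t=0$ is the germ of $C$, so $\cZ$ is normal. The map $(y,t)\mapsto(t^wy,t)$ identifies $\cZ\setminus C$ with an open subset of $X\times\C^*$. The degenerations of the $D_i$ give a divisor $\Delta_\cZ$ with $\Delta_\cZ|_C=\Delta_0$.

Consider the form $\tilde\sigma=(\tilde a/\tilde b)(dy\wedge dt)^r$. Outside $C$ it is the pull-back of $\sigma\otimes(dt)^r$, up to a power of $t$. Along $C$ it has neither a zero nor a pole. Thus $\dv\tilde\sigma=-r\Delta_\cZ$, and $K_\cZ+\Delta_\cZ$ is $\Q$-Cartier. The space $\cZ$ is smooth along the regular locus of $C$, and restriction to this locus gives (1).

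Let $\lambda<\lct(C,\Delta_0;\ini\fa)$ be a positive rational number and let $\tilde\fa$ be the degeneration of $\fa$. Fix an integer $k>\lambda$. Let $H_1,\dots,H_k$ be the divisors of general linear combinations of generators of $\tilde\fa$, and put $B=\Delta_\cZ+\frac\lambda k\sum H_j$. By Bertini's theorem $(C,B|_C)$ is klt at the vertex. By inversion of adjunction $(\cZ,B)$ is klt near the origin, and so is $(\cZ,\Delta_\cZ,\tilde\fa^\lambda)$. At a point $(0,t)$ with $t\neq0$, this triple is the product of $(X,\Delta,\fa^\lambda)$ with a disc. This proves (2).
\end{proof}

\subsection{K-semistable cones}

A {\em log Fano cone} $(C,\Delta_0,\xi)$ is an affine klt pair with a good torus action and a Reeb vector $\xi$. The vector $\xi$ assigns a positive real weight to every nonconstant homogeneous function. It thus defines a valuation centred at the vertex, which we also denote by $\xi$. We need K-semistability only through the theorem of Li and Xu that the cone is K-semistable if and only if $\xi$ minimizes the normalized volume (\cite{LX}).

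\begin{theorem}[\cite{XZ3}]
\label{T::bounded}
Fix $n$, $r$ and $\varepsilon>0$. The $n$-dimensional K-semistable log Fano cones with coefficients in $\frac1r\Z$ and local volume at least $\varepsilon$ are bounded. That is, they occur as fibres of finitely many $\Q$-Gorenstein families of klt singularities, each with a fibrewise good action of a torus $T$, in such a way that $\xi$ is a Reeb vector of $T$.
\end{theorem}

\begin{proposition}
\label{P::degrees}
There is a constant $D=D(n,r,\varepsilon)\geq1$ with the following property. Let $(C,\Delta_0,\xi)$ be as in Theorem \ref{T::bounded}, scaled so that $A(\xi)=1$. Then the coordinate ring of $C$ has homogeneous generators with weights in $[1/D,D]$ whose ideal of relations is generated in weights at most $D$.
\end{proposition}

\begin{proof}
We stratify the bases. We may then assume that each family has a connected affine base and a homogeneous generator of some multiple of its relative log canonical sheaf. By flatness the Reeb cone and the function $\vol(\xi)$ do not depend on the fibre. Neither does $A(\xi)$, which is determined by the weight of the generator.

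The minimizer of the normalized volume of an algebraic singularity is unique up to scaling (\cite{XZ1}). So all K-semistable cones occurring in one family have the same vector $\xi$ with $A(\xi)=1$. It now suffices to fix a finite homogeneous presentation of each family.
\end{proof}

\section{The main theorems}

\subsection{The algebraic theorems}

\begin{theorem}[\cite{Blum}, \cite{LX}, \cite{Xu}, \cite{XZ1}, \cite{XZ2}]
\label{T::alg}
At a closed point of an algebraic klt pair, the normalized volume has a minimizer $v$. It is unique up to scaling and quasi-monomial, and $\gr_vR$ is finitely generated. The variety $\Spec\gr_vR$, with the degeneration of the boundary and the Reeb vector given by the grading, is a K-semistable log Fano cone.
\end{theorem}

This cone is called the {\em stable degeneration}.

A normal germ $(X,x)$ is a {\em symplectic singularity} if its regular locus carries a holomorphic symplectic form $\omega$ which extends holomorphically to a resolution (\cite{Beauville}). The top power of $\omega$ generates the canonical sheaf, so $X$ is Gorenstein and canonical, hence klt. We call $(X,x,\omega)$ {\em conical} if it is isomorphic, together with its form, to the germ at the vertex of an affine symplectic variety with a good $\C^*$-action for which the form is homogeneous of positive weight.

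\begin{theorem}[\cite{XZ4}, Theorem 1.2 and the discussion following it]
\label{T::XZ}
A symplectic singularity is conical if both the variety and the form are algebraic.
\end{theorem}

\subsection{The analytic stable degeneration theorem}

\begin{theorem}
\label{T::main}
Let $(X,\Delta,x)$ be a complex analytic klt germ of dimension $n\geq2$, where $\Delta$ is an effective $\Q$-divisor.
\begin{enumerate}
\item The normalized volume has a minimizer $w$. It is unique up to scaling and quasi-monomial.
\item The ring $\gr_w\cO_{X,x}$ is a finitely generated $\C$-algebra.
\item The induced degeneration $(C,\Delta_0,\xi)$ is a K-semistable log Fano cone with the same local volume as $(X,\Delta,x)$.
\item For every $N$ there is an algebraic klt germ $(X',\Delta',x')$ whose stable degeneration is $(C,\Delta_0,\xi)$ and which satisfies
$$\cO_{X',x'}/\fm_{x'}^N\simeq\cO_{X,x}/\fm_x^N .$$
\end{enumerate}
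\end{theorem}

By (3), every local volume of an analytic klt germ is the local volume of an algebraic one of the same dimension.

\medskip
{\em Example.} Consider the double suspension of Whitney's example,
$$X=\{uv=ab(b-a)(b-(3+t)a)(b-4e^ta)\}\subset(\C^5,0).$$
Its section $t=0$ is a compound Du Val singularity, so $X$ is klt. Along the singular line, the splitting lemma attaches to $X$ five points of a projective line. In an algebraic model of $X$ their cross-ratios would be algebraic functions on a curve. But $3+t$ and $4e^t$ are algebraically independent. So $X$ is not algebraic, and it is covered by Theorem \ref{T::main} but not by Theorem \ref{T::alg}.

\subsection{Kaledin's conjecture for complex spaces}

No such example exists among symplectic singularities.

\begin{theorem}
\label{T::sympl}
Every complex analytic symplectic singularity $(X,x,\omega)$ is isomorphic to a germ of an algebraic variety with an algebraic symplectic form. Consequently it is conical.
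\end{theorem}

\section{Proof of the stable degeneration theorem}

\subsection{Algebraic models}
\label{SS::models}

Choose a finite map $z:(X,x)\to(\C^n,0)$. Put $P=\C\{z\}$ and $\fn=(z_1,\dots,z_n)$. Since $R$ is Cohen--Macaulay, it is a free $P$-module. We fix a basis $e_1,\dots,e_d$, so that $R$ is $P^d$ with a multiplication table whose entries lie in $P$.

The canonical module of $R$ is $\Hom_P(R,P)$, the form $dz=dz_1\wedge\dots\wedge dz_n$ corresponding to the trace $\Tr$. As $\Delta$ is effective, division by $\sigma$ is an $R$-linear map
$$\varphi:\Hom_P(R,P)^{\otimes r}\longrightarrow R .$$
We put
$$g=\varphi(\Tr^{\otimes r}),\qquad \delta=z_1\det(\Tr(e_ie_j)).$$
Then $\sigma=(dz)^r/g$. The function $\delta$ is nonzero and vanishes at $x$.

Popescu's theorem states that a regular homomorphism of Noetherian rings is a filtered colimit of smooth ones (\cite{Popescu}). Hence $P$ is a filtered colimit of smooth $\C[z]$-algebras $\cO(S)$. The algebra $R$ and the map $\varphi$ are finitely presented data, so they descend to one of these algebras. We obtain a finite flat morphism of affine schemes of finite type
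$$\cX\longrightarrow S$$
with a map like $\varphi$, and hence with functions which we again call $g$ and $\delta$. We call $\cX$ a {\em model} of $X$.

Let $o\in S$ be the image of the closed point of $\Spec P$. After shrinking $S$, there are functions $s_1,\dots,s_m$ such that $(z,s):S\to\C^{n+m}$ is \'etale and $o$ is the only point above the origin. The homomorphism $\cO(S)\to P$ sends $s_i$ to a series $s_i(z)\in\fn$. There is only one point of $\cX$ above $o$, and we call it $x$. Near this point
$$X=\{h_1=\dots=h_m=0\}\subset\cX,\qquad h_i=s_i-s_i(z).$$
The $h_i$ form a regular sequence and $X$ is normal. So the germs
$$X_k=\{h_{k+1}=\dots=h_m=0\},\qquad X_0=X,\quad X_m=(\cX,x),$$
are normal. We shrink $S$ so that $\cX$ is a normal variety.

Put $\Sigma=(dz\wedge ds)^r/g$ and $\cD=-\frac1r\dv\Sigma$. The descended map $\varphi$ is division by $\Sigma$ and it takes regular values, so $\cD$ is effective. Since $dz\wedge ds=dz\wedge dh$, the form $\sigma$ is the iterated residue of $\Sigma/(h_1\cdots h_m)^r$. Thus restricting $\cD$ successively to the $X_k$ gives $\Delta$.

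\subsection{Approximation with bounded volume}

Let $s'(z)$ be a polynomial map with $s'(z)\equiv s(z)$ modulo $\fn^{N+1}$. It defines an algebraic slice
$$X'=\{s=s'(z)\}\subset\cX ,$$
and we mark all objects attached to this slice by a prime. Its analytic local ring $R'$ at $x$ is again $P^d$. The multiplication table of $R'$ and the elements $g',\delta'$ are congruent modulo $\fn^{N+1}$ to those of $R$.

If $X'$ is normal and $g'\neq0$, we put $\sigma'=(dz)^r/g'$ and $\Delta'=-\frac1r\dv\sigma'$. This divisor is effective for the same reason as $\cD$.

\begin{proposition}
\label{P::approx}
There are constants $c,\varepsilon>0$ such that, for every $N$, the map $s'$ can be chosen with the following properties.
\begin{enumerate}
\item $X'$ is normal at $x$, we have $\delta'g'\neq0$, and $(X',\Delta'+c\dv(\delta'g'))$ is klt at $x$.
\item The local volume of $(X',\Delta',x)$ is at least $\varepsilon$.
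\end{enumerate}
\end{proposition}

\begin{proof}
Choose a rational number $c>0$ such that $(X,\Delta+2c\dv(\delta g))$ is klt. On $\cX$ put $B_\lambda=\cD+\lambda\dv(\delta g)$. We apply inversion of adjunction to $X_0\subset X_1\subset\dots\subset X_m$ in turn. For every rational $\tau\in[0,1)$ we find that
\begin{equation}
\label{E::klt}
\big(\cX,\;B_{2c}+\tau\dv(h_1\cdots h_m)\big)\quad\text{is klt at }x.
\end{equation}

Let $\bar s_i(z)$ be the Taylor polynomial of degree $N$ of $s_i(z)$. Let $\fb$ be the ideal of $\cX$ generated by the $s_i-\bar s_i(z)$ and by the monomials of degree $N+1$ in $z$. This ideal is algebraic, its zero set is $\{x\}$, and its analytification contains the $h_i$.

Take a log resolution $\mu:Y\to\cX$ of $B_{2c}$ and $\fb$, and write
$$K_Y+B_Y=\mu^*(K_\cX+B_c),\qquad \fb\,\cO_Y=\cO_Y(-F).$$
Let $E$ be a component of $F$. We have $\ord_Eh_i\geq\ord_E\fb$. Letting $\tau$ tend to $1$ in (\ref{E::klt}), we see that the log discrepancy of $E$ with respect to $B_{2c}$ is at least $m\ord_E\fb$. With respect to $B_c$ it is strictly larger, because $\delta(x)=0$. Moreover $(\cX,B_c)$ is klt at $x$. So, after shrinking $\cX$, all coefficients of $B_Y+mF$ are less than $1$.

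Let $h'_1,\dots,h'_m$ be general linear combinations of the given generators of $\fb$. Up to an invertible linear substitution they have the form $s_i-s'_i(z)$ with $s'\equiv s$ modulo $\fn^{N+1}$. Let $X'$ be their zero scheme. By Bertini's theorem $X'\setminus\{x\}$ is normal, and $\delta'g'$ vanishes on none of its components. Since $X'$ is Cohen--Macaulay of dimension $n\geq2$, it is normal.

We have $\mu^*\dv h'_i=F+M_i$, where the $M_i$ are general members of a base point free system. Their intersection $Y'$ is smooth and transverse to all strata of the normal crossing divisor. So $Y'\to X'$ is a log resolution, and adjunction gives
$$K_{Y'}+(B_Y+mF)|_{Y'}=\mu^*\big(K_{X'}+\Delta'+c\dv(\delta'g')\big).$$
This proves (1).

Let $v$ be the minimizer of $(X',\Delta',x)$ and let $v_0$ be its restriction to $\C(z)$. By (1) we have $v(g')\leq A(v)/c$. The relation $(dz)^r=g'\sigma'$ gives
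$$A_{\C^n}(v_0)=A(v)+\tfrac1r\,v(g')\leq\big(1+\tfrac1{rc}\big)A(v).$$
The map $\C[z]/\fa_p(v_0)\to\cO_{X',x}/\fa_p(v)$ is injective, so $\vol(v_0)\leq\vol(v)$. Since $\nv(v_0)\geq n^n$, assertion (2) holds with $\varepsilon=n^n(1+\frac1{rc})^{-n}$.
\end{proof}

\subsection{Transfer of the valuation}
\label{SS::transfer}

Let $D=D(n,r,\varepsilon)$ be the constant of Proposition \ref{P::degrees}. It does not depend on $N$, so we may fix
\begin{equation}
\label{E::N}
N>nD\,(D+1/c).
\end{equation}
Take $X'$ as in Proposition \ref{P::approx}. Let $v'$ be the minimizer of $(X',\Delta',x)$ with $A(v')=1$, and let $(C,\Delta_0,\xi)$ be its stable degeneration. By Izumi's inequality (\cite{Li}), the filtration of $v'$ is linearly equivalent to the adic filtration. Hence $v'$ extends to $R'$ with the same graded ring $\Gamma$.

Propositions \ref{P::A} and \ref{P::initial}(1) give $A(\xi)=A(v')=1$, and clearly $\vol(\xi)=\vol(v')$. So the cone has local volume at least $\varepsilon$, and its coefficients lie in $\frac1r\Z$. By Proposition \ref{P::degrees},
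$$\Gamma=\C[y_1,\dots,y_e]/I_0,$$
where $y_i$ has weight $w_i\in[1/D,D]$ and $I_0$ is generated in weights at most $D$. We order the variables so that $y_1,\dots,y_n$ are algebraically independent in $\Gamma$.

Choose $f'_i\in R'$ with $\ini f'_i=y_i$. These elements define a surjection $\rho':\C\{y\}\to R'$, which maps the weight filtration onto the filtration of $v'$. Its kernel $I'$ satisfies $\ini I'=I_0$.

Let $f_i\in R$ be the element having the same coordinates in $P^d$ as $f'_i$. The identity of $P^d$ induces a ring isomorphism
$$R/\fm^N\simeq R'/\fm'^N$$
which sends $f_i$ to $f'_i$. So the $f_i$ define a surjection $\rho:\C\{y\}\to R$, and its kernel $I$ satisfies
$$I+(y)^N=I'+(y)^N .$$
Every element of $(y)^N$ has weight at least $N/D>D$. Each generator of $I_0$ is the initial form of an element of $I'$, and therefore also of an element of $I$. Thus $\ini I\supset I_0$. The ideal $I_0$ is prime and both ideals have dimension $n$, so
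$$\ini I=I_0 .$$
Consequently the weight filtration defines a valuation $w$ of $R$ with $\gr_wR=\Gamma$. By Proposition \ref{P::A} it is quasi-monomial.

It remains to compare the boundaries. We use the following observation.

\medskip
{\em Assertion. Let $a\in R$ and $a'\in R'$ have the same image in $R/\fm^N$, and suppose that $v'(a')<N/D$. Then $\ini a=\ini a'$ in $\Gamma$.}

\medskip
Indeed, write $a'=\rho'(F)$ with $F$ of weight $v'(a')$. Then $a=\rho(F+F_1)$ for some $F_1\in(y)^N$, and $F_1$ has larger weight than $F$.

The derivations $\partial_j=\partial/\partial z_j$ extend to the fraction field of $R$. Let $M_f$ denote the matrix of multiplication by $f$ in the basis $(e_k)$. The difference $M_{\partial_jf}-\partial_jM_f$ is a commutator with $M_f$, and $M_f$ commutes with $M_{e_k}$. Hence
$$\Tr(e_k\,\partial_jf)=\operatorname{tr}(M_{e_k}\,\partial_jM_f).$$
By Cramer's rule $\delta\,\partial_jf$ lies in $R$. Its coordinates are universal polynomials in $z_1$, the multiplication table, the coordinates of $f$, and their first derivatives. It follows that
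$$J=\det(\delta\,\partial_jf_i)_{i,j\leq n}\in R
\quad\text{and}\quad
J'=\det(\delta'\partial_jf'_i)_{i,j\leq n}\in R'$$
have the same image in $R/\fm^N$. Moreover
\begin{equation}
\label{E::sigma}
\sigma=\frac{\delta^{nr}}{J^rg}\,(df)^r,\qquad
\sigma'=\frac{\delta'^{\,nr}}{J'^{\,r}g'}\,(df')^r .
\end{equation}

By Proposition \ref{P::approx}(1), both $v'(\delta')$ and $v'(g')$ are at most $1/c$. Proposition \ref{P::A} gives
$$1=\sum_{i=1}^nw_i+n\,v'(\delta')-v'(J')-\tfrac1r\,v'(g'),$$
whence $v'(J')\leq nD+n/c$. In view of (\ref{E::N}), the assertion applies to all three elements:
$$\ini\delta=\ini\delta',\qquad\ini g=\ini g',\qquad\ini J=\ini J'.$$
By (\ref{E::sigma}) and Proposition \ref{P::initial}(1), the degeneration of $\Delta$ with respect to $w$ is $\Delta_0$. By Proposition \ref{P::A}, $A(w)=A(v')=1$.

We have shown that $w$ degenerates $(X,\Delta,x)$ to the K-semistable cone $(C,\Delta_0,\xi)$, and that $\nv(w)=\nv(\xi)$.

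\subsection{Minimality and uniqueness}

We follow the method of initial ideals of Li and Xu (\cite{LX}). Let $v$ be a valuation of $R$ of finite log discrepancy, scaled so that $A(v)=1$. The initial ideals with respect to $w$,
$$\fb_p=\ini\fa_p(v)\subset\Gamma ,$$
form a graded sequence, and $\fb_p$ has the same colength as $\fa_p(v)$. Proposition \ref{P::initial}(2) gives
$$\lct(\fb_\bullet)=\lim_{p\to\infty}p\lct(\fb_p)\leq\sup_p\,p\lct(\fa_p(v))\leq1 .$$

On an algebraic klt pair, a finite log canonical threshold of a graded sequence is computed by a valuation (\cite{Xu}, Theorem 1.1). So there is a valuation $u$ on $C$ with
$$A(u)=\lct(\fb_\bullet)\leq1,\qquad u(\fb_p)\geq p\ \text{ for all }p.$$
It is centred at the vertex and satisfies $\vol(u)\leq\vol(v)$. Since the cone is K-semistable,
\begin{equation}
\label{E::chain}
\nv(v)\geq\nv(u)\geq\nv(\xi)=\nv(w).
\end{equation}
Thus $w$ is a minimizer.

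Suppose that $v$ is also a minimizer. Then equality holds throughout (\ref{E::chain}), so $A(u)=1$ and $u$ is a minimizer on $C$. The uniqueness statement of Theorem \ref{T::alg} gives $u=\xi$. The inequality $\xi(\fb_p)\geq p$ now says that $\fa_p(v)\subset\fa_p(w)$. Applying this to powers of an element, we get $v\leq w$ on $R$.

Assume that $v(f)<w(f)$ for some $f\in R$. Put $\theta=1-v(f)/w(f)>0$ and $k=\lceil p/w(f)\rceil$. Multiplication by $f^k$ is an injection
$$R/\fa_{p-kv(f)}(v)\longrightarrow\fa_p(w)/\fa_p(v).$$
Its source surjects onto $R/\fa_{p-kv(f)}(w)$. The volume of $w$ is a limit, because $\Gamma$ is finitely generated. Letting $p$ tend to infinity, we obtain
$$\vol(v)\geq(1+\theta^n)\vol(w).$$
This contradicts $\nv(v)=\nv(w)$. Hence $v=w$.

This proves (1), (2) and (3). The integer $N$ in (\ref{E::N}) can be taken arbitrarily large, and by uniqueness the resulting valuation $w$ is always the same. This proves (4) and completes the proof of Theorem \ref{T::main}.

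\section{Symplectic singularities}

We now prove Theorem \ref{T::sympl}. Let $(X,x,\omega)$ be a symplectic singularity of dimension $n=2\kappa$. We use the models of Subsection \ref{SS::models}, with $\Delta=0$.

In Namikawa's theory, deformations of a symplectic variety are governed by the variation of the class of the form (\cite{Namikawa}). Here we construct a model on which $\omega$ extends to an exact form, and we apply Moser's path method (\cite{Moser}).

\subsection{Extension of a primitive}

By Proposition \ref{P::exact} of the appendix, there are a projective resolution $Y\to X$ and a holomorphic $1$-form $\alpha$ on $Y$ with $d\alpha=\omega$.

\begin{proposition}
\label{P::extend}
There are a model $\cX$ and an algebraic $1$-form $\tilde\alpha$ on its regular locus whose restriction to the regular locus of $X$ is $\alpha$.
\end{proposition}

Note that $\cX$ is smooth at the regular points of $X$, since $X$ is cut out by a regular sequence.

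\begin{proof}
By relative GAGA we regard $Y$ as a projective scheme over $R$, hence over $P$. We have $H^1(Y,\cO_Y)=0$ because the singularity is rational.

We write $\Omega_{-/\C}$ for K\"ahler differentials in the sense of commutative algebra, with no finiteness or continuity condition. By Popescu's theorem $\Omega_{P/\C}$ is a flat $P$-module. The kernel $L$ of the natural surjection
$$\Omega_{P/\C}\longrightarrow\bigoplus_jP\,dz_j$$
is a direct summand, so it is flat as well. There is an exact sequence of quasi-coherent sheaves
$$0\longrightarrow L\otimes_P\cO_Y\longrightarrow\Omega_{Y/\C}\longrightarrow\Omega^1_Y\longrightarrow0,$$
where $\Omega^1_Y$ is the coherent sheaf whose analytification is the sheaf of holomorphic $1$-forms. Right exactness is seen by embedding $Y$ in a projective space over $P$. The first map is injective at the generic point, because the function field of $Y$ is finite over that of $P$. Its source is torsion free, so it is injective.

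By flatness,
$$H^1(Y,L\otimes_P\cO_Y)=L\otimes_PH^1(Y,\cO_Y)=0 .$$
Hence $\alpha$ lifts to a section of $\Omega_{Y/\C}$. We restrict this lift to the regular locus $U$ of $\Spec R$, over which we may assume the resolution to be an isomorphism.

The scheme $\Spec R$ is the limit of its models, and $U$ is quasi-compact. So $U$ is the preimage of an open subset $\cU$ of some model. K\"ahler differentials commute with filtered colimits, and so do sections over a quasi-compact separated scheme. After passing to a further model, our lift therefore comes from an algebraic $1$-form $\tilde\alpha$ on $\cU$.

The complement of $\cU$ meets $X$ in the singular locus of $X$, which has dimension at most $n-2$. As $X$ is given by $m$ equations, this complement has codimension at least two in $\cX$ near $x$. After shrinking $\cX$, the form $\tilde\alpha$ extends to its regular locus.
\end{proof}

\subsection{Rigidity of the slice}

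Fix such a model and put $\Omega=d\tilde\alpha$. The variety $\cX$ is Gorenstein at $x$, because $X$ is. Let $\nu$ be an algebraic generator of its canonical sheaf. For holomorphic germs $F_1,\dots,F_m$ on $(\cX,x)$, define a function $\Lambda(F_1,\dots,F_m)$ on the regular locus by
$$\Omega^\kappa\wedge dF_1\wedge\dots\wedge dF_m=\Lambda(F_1,\dots,F_m)\,\nu .$$
By normality it extends holomorphically to $(\cX,x)$. The operator $\Lambda$ is alternating and is a derivation in each argument. In particular, its value at $x$ depends only on the $1$-jets of the $F_i$.

Up to sign, the restriction of $\Lambda(h_1,\dots,h_m)$ to $X$ is the quotient of $\omega^\kappa$ by the residue of $\nu/(h_1\cdots h_m)$. Both forms generate the canonical sheaf of $X$, so
$$\Lambda(h_1,\dots,h_m)(x)\neq0 .$$

Let $\ell_i(z)$ be the linear part of $s_i(z)$, and put
$$q_i=s_i(z)-\ell_i(z)\in\fn^2,\qquad h^t_i=h_i+tq_i,\qquad X^t=\{h^t=0\}.$$
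Then $X^0=X$, while $X^1=\{s=\ell(z)\}$ is algebraic. The $1$-jet of $h^t$ at $x$ does not depend on $t$, so $\Lambda(h^t_1,\dots,h^t_m)$ is a unit for every $t$. We define vector fields on $(\cX,x)$ by
$$V^t_i(F)=\frac{\Lambda(h^t_1,\dots,h^t_{i-1},F,h^t_{i+1},\dots,h^t_m)}{\Lambda(h^t_1,\dots,h^t_m)},
\qquad \zeta^t=-\sum_{i=1}^mq_iV^t_i .$$
They depend holomorphically on $t$. We have $V^t_i(h^t_i)=1$ and $V^t_i(h^t_j)=0$ for $j\neq i$, so
$$\partial_th^t+\zeta^t(h^t)=0 .$$
The field $\zeta^t$ vanishes at $x$. Its flow $\phi^t$ is therefore defined on a neighbourhood of $x$ for all $t\in[0,1]$. It fixes $x$ and satisfies $h^t\circ\phi^t=h$. Thus $\phi^t$ maps $(X,x)$ isomorphically onto $(X^t,x)$.

We claim that $\phi^t$ preserves the forms. Let $p$ be a regular point of $X^t$ near $x$ and put $T=T_pX^t$. The form $\Omega$ is non-degenerate on $T$, because $\Lambda(h^t_1,\dots,h^t_m)$ does not vanish at $p$. So there is a unique vector $W_i\in T_p\cX$ which is $\Omega$-orthogonal to $T$ and on which the $dh^t_j$ take the same values as on $V^t_i$. On the subspace
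$$T\oplus\C W_i=\bigcap_{j\neq i}\ker dh^t_j$$
the kernel of $\Omega$ is spanned by $W_i$. On this subspace we thus have
$$\Omega^\kappa\wedge dF=dF(W_i)\;\Omega^\kappa\wedge dh^t_i ,$$
and this shows that $V^t_i(p)=W_i$. Hence $i_{\zeta^t}\Omega$ restricts to zero on $X^t$. Since $\Omega$ is closed,
$$\frac{d}{dt}\big((\phi^t)^*\Omega\big)\big|_X=d\big((\phi^t)^*i_{\zeta^t}\Omega\big)\big|_X=0$$
on the regular locus. This proves the claim.

Consequently $\phi^1$ is an isomorphism
$$(X,x,\omega)\simeq(X^1,x,\Omega|_{X^1}).$$
On the right, both the variety and the form are algebraic. By Theorem \ref{T::XZ} this germ is conical. This completes the proof of Theorem \ref{T::sympl}.

\section{Appendix: Exactness of the symplectic form}

The Hodge-theoretic argument below is the one used by Kaledin in the algebraic case (\cite{K1}). We include it to show that it needs only the projectivity of the fibre.

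\begin{proposition}
\label{P::exact}
Let $\pi:Y\to X$ be a projective resolution of a rational singularity $(X,x)$. After shrinking $X$, every closed holomorphic $2$-form on $Y$ is the differential of a holomorphic $1$-form.
\end{proposition}

\begin{proof}
The reduced fibre $E=\pi^{-1}(x)$ is projective, and
$$(R^2\pi_*\C)_x=H^2(E,\C).$$
This space carries a mixed Hodge structure, computed on a simplicial resolution of $E$ by smooth projective varieties. Its Hodge types $(p,q)$ satisfy $p,q\geq0$ and $p+q\leq2$ (\cite{Deligne}). Pulling forms back to the simplicial resolution, we see that the image of $(R^2\pi_*\Omega_Y^{\geq p})_x$ in $H^2(E,\C)$ lies in $F^p$.

Since $R^2\pi_*\cO_Y=0$, this image is the whole space for $p=1$. So there are no types $(0,q)$. By conjugation there are no types $(p,0)$, and hence $F^2=0$. The class of a closed holomorphic $2$-form in $(R^2\pi_*\C)_x$ therefore vanishes.

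Let $Z^p$ be the sheaf of closed holomorphic $p$-forms on $Y$. The exact sequences
$$0\to\C\to\cO_Y\to Z^1\to0,\qquad 0\to Z^1\to\Omega^1_Y\to Z^2\to0$$
give maps
$$\pi_*Z^2/d(\pi_*\Omega^1_Y)\longrightarrow R^1\pi_*Z^1\longrightarrow R^2\pi_*\C .$$
The first is injective, and so is the second because $R^1\pi_*\cO_Y=0$. Their composition sends a closed form to its class, which we have seen to vanish at $x$. This proves the proposition.
\end{proof}

\end{document}
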